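\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\avg}{avg}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HC}{\mathcal H}
\newcommand{\EC}{\mathcal E}
\newcommand{\Jdet}{\mathcal J^{\mathrm{det}}}
\newcommand{\Jmix}{\mathcal J^{\mathrm{mix}}}
\newcommand{\dua}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}

\title{Slater determinants with prescribed density and current}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the particle numbers $N$ for which the density and
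paramagnetic current density of every state of finite kinetic energy are
reproduced by a Slater determinant of finite kinetic energy. For spinless
fermions in three dimensions this holds if and only if $N\geq4$. No
regularity or decay of the velocity field is assumed. We also settle the
case $N=3$, which Lieb and Schrader left open. A three-electron determinant
exists under their hypotheses on the vorticity, but it need not exist for
a compactly supported $C^1$ velocity field. The obstruction also gives a
continuous, compactly supported function of mean zero that is not the
Jacobian of any planar $H^1_{\mathrm{loc}}$ map. This answers the planar
surjectivity question of Coifman, Lions, Meyer and Semmes in the negative.
\end{abstract}
\maketitle

\section{Introduction}

Electrons in a magnetic field are described in current-density-functional
theory by their density $\rho$ and paramagnetic current density
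$j$~\cite{VR}. The Kohn--Sham version of the theory replaces the interacting
state by a Slater determinant with the same pair $(\rho,j)$. For the
Kohn--Sham kinetic energy to be defined, such a determinant must exist and
have finite kinetic energy.

When only $\rho$ is prescribed, existence follows from the construction of
Harriman and Lieb~\cite{Harriman,Lieb}. The problem with a current was
studied by Lieb and Schrader~\cite{LS}. They solved it for all $N$ when the
velocity $v=j/\rho$ is curl-free. For $N\geq4$ they allowed a vorticity
$w=\curl v$ such that
\begin{equation}\label{LS}
 |w(x)|+|\nabla w(x)|\leq C\prod_{k=1}^3(1+x_k^2)^{-(1+\alpha)/2}
 \quad\text{for some }\alpha>0.
\end{equation}
They gave a counterexample for $N=2$ (see also~\cite{TME}) and left $N=3$
open. Other sufficient conditions are known for mixed
states~\cite{TKH,CLT}. Finite kinetic energy gives no control of $\nabla w$
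and no pointwise bound on $w$. Hence \eqref{LS} covers only part of the
domain of the theory, even for large $N$.

Here we consider all pairs of finite kinetic energy and all $N$.

\emph{Four or more electrons.} We show that the pair of any mixed state is
carried by four orbitals, whose kinetic energy is larger by at most a
universal factor (Theorem~\ref{thm-compression}). A separate argument makes
orbitals orthonormal without changing the pair
(Proposition~\ref{prop-ortho}). Together they show that determinantal and
mixed-state $N$-representability coincide for $N\geq4$
(Theorem~\ref{thm-main}).

\emph{Three electrons.} The question of Lieb and Schrader has a positive
answer under a condition weaker than \eqref{LS}
(Theorem~\ref{thm-three}). Some smoothness is indispensable: there is a
velocity in $C^1_c$ that three orbitals of finite kinetic energy cannot
carry (Theorem~\ref{thm-counter}). The threshold $N=4$ is therefore sharp.

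\emph{The planar Jacobian.} Coifman, Lions, Meyer and Semmes~\cite{CLMS}
proved that every function in the real Hardy space is an absolutely
convergent series of Jacobians, and asked whether one Jacobian suffices.
Iwaniec~\cite{Iwaniec} conjectured that it does, also for $L^p$ data.
Negative results are known for bi-Lipschitz maps~\cite{BK,McM}, for
inhomogeneous Sobolev spaces~\cite{Lindberg}, and under a boundary
condition~\cite{GKL}. We are not aware of an earlier answer to the question
itself. Our obstruction shows that in the plane the answer is negative,
even locally (Theorem~\ref{thm-jacobian}).

\emph{Method.} We start from an idea of Csirik, Laestadius, Penz and
Tellgren~\cite{CLPT}. They turn a mixed state of electrons and photons into
a pure one with the same density and current. To do so they discard the
uncontrolled part of the state and then restore the lost current
\emph{exactly}, using plane waves with position-dependent weights
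\cite[Appendix~C]{CLPT}. Their purification uses infinitely many photon
modes. We carry out the same removal and repair inside $\CC^4$. The part
that is discarded is selected by Lipschitz truncation~\cite{AF}, and the
plane waves are replaced by corrugations in the manner of Nash and
Gromov~\cite{Nash,Gromov}, whose wavelength tends to zero at the boundary
of the region under repair. The same four orbitals can then be reused at
every scale. The counterexample accumulates energy over many separated
scales, as do those of~\cite{BK,McM}.

\emph{Organization of the paper.} Section~\ref{sec-prelim} fixes notation
and lists the standard tools. Section~\ref{sec-results} contains the
statements and Section~\ref{sec-proofs} their proofs.

\section*{Disclosure of AI use}
This article was written by an AI system. The proofs have not been formally
verified.

\section{Preliminary notions}\label{sec-prelim}

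\subsection{Densities and currents}

Let $\HC$ be a separable complex Hilbert space, with inner product linear
in the second argument. For $f\in H^1_{\mathrm{loc}}(\RR^3;\HC)$ put
\[
 \boxed{J(f)=\Im\dua{f}{\nabla f}.}
\]
For real $\lambda$ and $\chi$ we have
$J(\lambda e^{\ii\chi}f)=\lambda^2(J(f)+|f|^2\nabla\chi)$. In the sense of
distributions,
\begin{equation}\label{curl}
 \partial_kJ_l(f)-\partial_lJ_k(f)=2\Im\dua{\partial_kf}{\partial_lf}.
\end{equation}
We write $a\equiv b$ if $\curl(a-b)=0$. For bounded fields on $\RR^3$ this
means that $a-b$ is the gradient of a Lipschitz function. Computing
$\nabla\Im\dua fg$ gives
\begin{equation}\label{difference}
 \begin{aligned}
 J(f)-J(g)&\equiv\Im\dua{f-g}{\nabla(f+g)},\\
 J(g+\xi)&\equiv J(g)+2\Im\dua{\xi}{\nabla g}+J(\xi).
 \end{aligned}
\end{equation}

Let $\Jdet_N$ be the set of pairs $(|\varphi|^2,J(\varphi))$, where
$\varphi\in H^1(\RR^3;\CC^N)$ has orthonormal components. These are the
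pairs of Slater determinants of finite kinetic energy. Let $\Jmix_N$ be the
corresponding set for all mixed states of $N$ spinless fermions. By
Coleman's theorem~\cite{Coleman}, their one-particle density matrices are
the operators $\sum_n\lambda_n|\psi_n\rangle\langle\psi_n|$ with
orthonormal $\psi_n$ and
\[
 0\leq\lambda_n\leq1,\qquad\sum_n\lambda_n=N,\qquad
 \sum_n\lambda_n\|\nabla\psi_n\|_2^2<\infty .
\]
The pair of such a state is $(|\Psi|^2,J(\Psi))$, where
\begin{equation}\label{purification}
 \Psi=(\sqrt{\lambda_n}\,\psi_n)_n\in H^1(\RR^3;\ell^2)
\end{equation}
is a purification of the density matrix.

We call $\varphi:\RR^3\to\CC^n$ \emph{diffuse} if the set
$\{x:0\neq\varphi(x)\in L\}$ has measure zero for every one-dimensional
complex subspace $L$.

\subsection{Tools from real analysis}

The letters $C,c$ denote positive absolute constants, and $\avg_B$ is the
mean over $B$. We use Kirszbraun's extension theorem, Morrey's inequality,
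the Calder\'on--Zygmund inequality and the maximal theorem, together with
the following facts.

\emph{Pointwise estimates}~\cite{AF,Hajlasz}. Let $\Psi\in H^1(\RR^3;\HC)$
and let $m$ be the Hardy--Littlewood maximal function of $|\nabla\Psi|$.
Then $\|m\|_2\leq C\|\nabla\Psi\|_2$. For $x,y$ outside a null set and all
$t>0$,
\begin{equation}\label{maximal}
 \avg_{B(x,t)}|\Psi-\Psi(x)|\leq Ct\,m(x),\qquad
 |\Psi(x)-\Psi(y)|\leq C|x-y|\,(m(x)+m(y)).
\end{equation}

\emph{Whitney covers}~\cite[Chapter~VI]{Stein}. For a closed, possibly empty
set $H\subset\RR^3$, put
\[
 \delta_H(x)=\min\{1,\dist(x,H)\}.
\]
The complement of $H$ is covered by balls $B_i=B(x_i,\delta_i/4)$, with
$\delta_i=\delta_H(x_i)>0$, whose doubles $2B_i$ have bounded overlap. There
are a partition of unity $\eta_i\in C_c^\infty(B_i)$ and cutoffs
$\tilde\eta_i\in C_c^\infty(2B_i)$ equal to one on $B_i$, all with $k$th
derivatives bounded by $C_k\delta_i^{-k}$. Suppose that $f$ is locally
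Lipschitz off $H$, with $|f|\leq C\delta_H$ and $|\nabla f|\leq C$. Then its
extension by zero is Lipschitz on $\RR^3$ and has zero gradient almost
everywhere on $H$. We make such extensions without comment.

\emph{Compensated compactness}~\cite{CLMS}. The right-hand side of
\eqref{curl} lies in the real Hardy space when $\nabla f\in L^2(\RR^3)$. By
duality with BMO and Sobolev extension from the unit ball $B$,
\begin{equation}\label{bmo}
 \Big|\int_B\psi\,\curl J(f)\Big|
 \leq C\|\psi\|_{\mathrm{BMO}(\RR^3)}\int_B|\nabla f|^2
\end{equation}
for $f\in H^1(B;\CC^3)$ and $\psi\in C_c^\infty(B)$.

\section{Main results}\label{sec-results}

\subsection{Compression and orthonormalization}

The auxiliary space in \eqref{purification} can always be replaced by
$\CC^4$.

\begin{theorem}[Compression to four orbitals]\label{thm-compression}
For every $\Psi\in H^1(\RR^3;\HC)$ there is a diffuse
$\varphi\in H^1(\RR^3;\CC^4)$ such that
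\[
 \boxed{|\varphi|^2=|\Psi|^2,\qquad J(\varphi)=J(\Psi),\qquad
 \|\nabla\varphi\|_2\leq C\|\nabla\Psi\|_2.}
\]
\end{theorem}

This may be viewed as a finite-energy version of the theorem of Narasimhan
and Ramanan on universal connections~\cite{NR}. The components of $\varphi$
need not be orthogonal, but this can be corrected afterwards.

\begin{proposition}[Orthonormalization at fixed density and current]
\label{prop-ortho}
If $\varphi\in H^1(\RR^3;\CC^N)$ is diffuse and $\|\varphi\|_2^2=N$, then
$(|\varphi|^2,J(\varphi))\in\Jdet_N$.
\end{proposition}

As in~\cite{LS}, orthogonality is obtained from phases, by a smooth
Hobby--Rice theorem of the type proved by Lazarev and Lieb~\cite{LL} (see
also~\cite{FS} for a topological approach). We let the phase of each orbital
depend only on its share of the density. One common phase then cancels the
change of current.

\subsection{Determinantal $N$-representability}

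\begin{theorem}[Equivalence of determinantal and mixed representability]
\label{thm-main}
We have
\[
 \boxed{\Jdet_N=\Jmix_N\quad\text{if and only if}\quad N\geq4.}
\]
\end{theorem}

Thus for $N\geq4$ the Kohn--Sham kinetic energy, defined by a constrained
search over determinants, is finite on the whole domain of the
Vignale--Rasolt functional. Our orthonormalization is not quantitative, so
we do not assert the bound of Theorem~\ref{thm-compression} for the
determinant itself.

For spin-$\frac12$ particles with prescribed spin-summed density and
current, the threshold is $N=2$. Indeed, for $N\geq2$ the two preceding
results represent $(2\rho,2j)$ by $2N$ orthonormal scalar orbitals. Divide
them by $\sqrt2$ and group them into $N$ spinors. A single spinor is
excluded by Theorem~\ref{thm-counter} below.

\subsection{Three electrons}

\begin{theorem}[Existence for regular vorticity]\label{thm-three}
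Let $\sqrt\rho\in H^1(\RR^3)$ and $\int\rho=3$. Let $v$ and $w=\curl v$ be
of class $C^1$, with
\begin{equation}\label{three-hyp}
 \int_{\RR^3}\rho|v|^2<\infty,\qquad
 \sup_{x_1,x_2}\int_\RR\big(|w|+|\nabla w|\big)\,dx_3<\infty .
\end{equation}
Then $(\rho,\rho v)\in\Jdet_3$.
\end{theorem}

Condition \eqref{LS} implies the second condition in \eqref{three-hyp}, so
the theorem of Lieb and Schrader extends to $N=3$.

\begin{theorem}[Nonexistence for a $C^1$ velocity]\label{thm-counter}
There is $v\in C_c^1(\RR^3;\RR^3)$ with the following property. Let
$N\leq3$, $\sqrt\rho\in H^1(\RR^3)$ and $\int\rho=N$, and let $\rho$ be a
positive constant on $(0,1)^3$. Then
$(\rho,\rho v)\in\Jmix_N\setminus\Jdet_N$.
\end{theorem}

The reason is a dimension count. Where the vorticity vanishes, the
covariant derivative of a map into the unit sphere of $\CC^3$ must have a
kernel. A new vortex ring of thickness $r$ and bounded vorticity then costs
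energy of order at least $r^2\log(1/r)$, while it occupies volume of order
$r^2$. There is room for about $r^{-2}$ generations of such rings.

\subsection{The planar Jacobian}

\begin{theorem}[A continuous function that is not a Jacobian]
\label{thm-jacobian}
There is $f\in C_c(\RR^2)$ with $\int f=0$ such that $\det\nabla u=f$ has no
solution $u\in H^1_{\mathrm{loc}}(\RR^2;\RR^2)$.
\end{theorem}

Such an $f$ belongs to the real Hardy space and to every $L^p$. Hence the
Jacobian maps neither $\dot W^{1,2}(\RR^2;\RR^2)$ onto the Hardy space nor
$\dot W^{1,2p}(\RR^2;\RR^2)$ onto $L^p$ for any $1<p<\infty$.

\section{Proofs}\label{sec-proofs}

\subsection{Local current shift lemma}

The following lemma repairs a current defect $e$ outside a closed set $H$
and leaves the map unchanged on $H$. The repair is exact except on a set of
small relative measure.

\begin{lemma}[Local current shift]\label{lem-repair}
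There are absolute constants $\eps_0>0$ and $C_0\geq1$ with the following
property. Let $0<\eps\leq\eps_0$ and let $H\subset\RR^3$ be closed. Let
$z:\RR^3\to\CC^3$ and $e:\RR^3\to\RR^3$ satisfy
\[
 |z|\leq\tfrac12,\qquad\Lip z\leq\eps,\qquad
 |e|\leq\eps\delta_H,\qquad|\curl e|\leq\eps.
\]
Then there are a closed set $H'\supset H$ and maps $z',e'$ such that:
\begin{enumerate}[(i)]
\item $z'=z$ on $H$, $|z'|\leq\frac12$, $\Lip z'\leq C_0$, and
$\nabla z'\neq0$ almost everywhere off $H$;
\item $J(z')+e'\equiv J(z)+e$ and $|e'|\leq\delta_{H'}$;
\item $|B\setminus H'|\leq C_0\eps^4|B|$ for every ball
$B=B(x,\delta_H(x)/4)$ with $x\notin H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\delta=\delta_H$. We use a small absolute constant $\tau$ and assume
$\eps\leq c\tau^3$. The constants $C$ do not depend on $\tau$. All pointwise
estimates below are made off $H$.

\medskip\noindent\textbf{Step 1. Smoothing and making room.}
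Off $H$, put
\[
 \tilde\delta=\sum_i\eta_i\delta_i,\qquad
 z^0=\sum_i\eta_iz(x_i),\qquad z^1=(1-\tau\tilde\delta)z^0 .
\]
On $H$, put $\tilde\delta=0$ and $z^0=z^1=z$. Then
$\delta/2\leq\tilde\delta\leq2\delta$ and
$|\nabla^k\tilde\delta|\leq C_k\delta^{1-k}$. Moreover,
$|z^0-z|\leq C\eps\delta$, $|\nabla z^0|\leq C\eps$ and
$|\nabla^2z^0|\leq C\eps/\delta$. Hence
\begin{equation}\label{z1}
 |z^1|\leq\tfrac12(1-\tau\tilde\delta),\qquad
 |\nabla z^1|\leq C\tau,\qquad|\nabla^2z^1|\leq C\tau/\delta .
\end{equation}
We have $J(z^1)=(1-\tau\tilde\delta)^2J(z^0)$, and therefore
$|\curl J(z^1)|\leq C\eps$. Define
\[
 e^1=e+\Im\dua{z-z^0}{\nabla(z+z^0)}
       +\big(1-(1-\tau\tilde\delta)^2\big)J(z^0).
\]
By \eqref{difference}, $J(z^1)+e^1\equiv J(z)+e$. The definition gives
$|e^1|\leq C\eps\delta$, and taking the curl of the last relation gives
$|\curl e^1|\leq C\eps$.

\medskip\noindent\textbf{Step 2. Choice of gauge.}
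The field $\eta_ie^1$ is supported in $B_i$. It is bounded by
$C\eps\delta_i$, and its curl is bounded by $C\eps$. Consider its Helmholtz
decomposition
\[
 \eta_ie^1=A_i+\nabla\chi_i,\qquad
 A_i=\curl(-\Delta)^{-1}\curl(\eta_ie^1),\qquad
 \chi_i=\Delta^{-1}\operatorname{div}(\eta_ie^1).
\]
The kernel bound $C|x|^{-2}$ and the Calder\'on--Zygmund inequality give
\[
 |A_i|+|\nabla\chi_i|\leq C\eps\delta_i,\qquad
 |\chi_i|\leq C\eps\delta_i^2,\qquad
 \|\nabla A_i\|_4^4\leq C\eps^4\delta_i^3 .
\]
Put $A=\sum_i(\tilde\eta_iA_i-\chi_i\nabla\tilde\eta_i)$. Then
$e^1=A+\nabla\sum_i\tilde\eta_i\chi_i$ on $\RR^3$, so $A\equiv e^1$. The
field $A$ is continuous, and
\begin{equation}\label{A}
 |A|\leq C\eps\delta,\qquad
 \int_{B(x,3\delta(x)/4)}|\nabla A|^4\leq C\eps^4\delta(x)^3 .
\end{equation}

\medskip\noindent\textbf{Step 3. Removal of the steep part.}
Let
\[
 H'=\{x:\ |A(x)-A(y)|\leq\tau^3|x-y|\text{ for all }y\in\RR^3\}.
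\]
This set is closed. By the first bound in \eqref{A}, the defining inequality
holds whenever $|x-y|\geq\delta(x)/4$. In particular, $H\subset H'$.

If $x\notin H'$, Morrey's inequality therefore gives $t<\delta(x)/4$ with
$\avg_{B(x,t)}|\nabla A|^4\geq c\tau^{12}$. If also
$x\in B(x_0,\delta(x_0)/4)$, then $B(x,t)\subset B(x_0,3\delta(x_0)/4)$. The
weak-type maximal inequality and \eqref{A} prove (iii), with constant
$C\tau^{-12}$.

Extend $A|_{H'}$ to a $\tau^3$-Lipschitz field $A'$ on $\RR^3$. After
projecting onto a ball we may assume $|A'|\leq\tau^3$. Since $A'=0$ on $H$,
we get $|A'|\leq\tau^3\delta$. Put $e'=A-A'$. By the definition of $H'$,
$|e'|\leq2\tau^3\delta_{H'}$. It remains to construct $z'$ satisfying (i)
and
\begin{equation}\label{goal}
 J(z')\equiv J(z^1)+A'.
\end{equation}

\medskip\noindent\textbf{Step 4. Waves of variable wavelength.}
Put $r=\tau^2\tilde\delta$. Choose a real $\beta\in C_c^\infty(-1,1)$ with
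$\sum_{n\in\ZZ}\beta(\cdot-n)^2=1$, and let
$\beta_n(x)=\beta(\log_3(1/r(x))-n)$. At each $x\notin H$, at most two
consecutive $\beta_n$ are nonzero, and for these $3^{-n}$ is comparable to
$r(x)$. Also $|\nabla^k\beta_n|\leq C_k\delta^{-k}$. For $t\in\RR$ define
\[
 s(x,t)=\sum_n\beta_n(x)\sin(3^nt),\qquad
 \boxed{g=s+\ii\big(s^2-\tfrac12\big).}
\]
The function $g$ has mean zero in $t$, and it never vanishes, since
\begin{equation}\label{g}
 |g|^2=s^4+\tfrac14\geq\tfrac14 .
\end{equation}
Let $G$ be its antiderivative in $t$ with mean zero.

Let $n$ be the smallest index with $\beta_n(x)\neq0$. The shift
$t\mapsto t+3^{-n}\pi$ reverses the real parts of $g$ and $G$ and preserves
their imaginary parts. Hence $\Im(\overline Gg)$ has mean zero. Let $P$ be
its antiderivative in $t$ with mean zero. Both $G$ and $P$ are trigonometric
polynomials in $t$ with boundedly many frequencies, all comparable to $1/r$.
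Thus
\[
 |\nabla_x^k\partial_t^lG|\leq C_{k,l}\,\delta^{-k}r^{1-l},\qquad
 |\nabla_x^k\partial_t^lP|\leq C_{k,l}\,\delta^{-k}r^{2-l}.
\]

For $l=1,2,3$ put $\zeta_l(x)=G(x,x_l)$ and $g_l(x)=g(x,x_l)$. Since
$r\leq2\tau^2\delta$,
\begin{equation}\label{zeta}
 |\zeta|\leq Cr,\qquad
 |\nabla\zeta-\operatorname{diag}(g_1,g_2,g_3)|\leq C\tau^2,\qquad
 |\nabla^2\zeta|\leq C/r.
\end{equation}
Subtracting the gradient of $\sum_lP(x,x_l)$ from $J(\zeta)$ gives
\[
 J(\zeta)\equiv b:=\sum_l\big(\Im(\overline G\,\nabla_xG)-\nabla_xP\big)(x,x_l),
 \qquad|b|\leq C\tau^2r,\quad|\nabla b|\leq C\tau^2 .
\]
Let $z^2=z^1+\zeta$ and $a=A'-b-2\Im\dua{\zeta}{\nabla z^1}$. By
\eqref{difference}, \eqref{z1} and \eqref{zeta},
\begin{equation}\label{a}
 J(z^2)+a\equiv J(z^1)+A',\qquad|a|\leq C\tau r,\qquad|\nabla a|\leq C\tau .
\end{equation}

\medskip\noindent\textbf{Step 5. The exact shift.}
We seek $z'=z^2+\xi$, where $\xi_l=-\ii g_lV_l$ with real amplitudes $V_l$.
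Then $J(\xi)=\sum_lV_l^2J(g_l)$ contains no derivative of $V$. By
\eqref{difference} and \eqref{a}, relation \eqref{goal} follows from the
\emph{algebraic} equation
\begin{equation}\label{algebraic}
 MV+\sum_lV_l^2J(g_l)=a,\qquad
 M_{kl}=2\Im\big(\ii\,\overline{g_l}\,\partial_kz^2_l\big).
\end{equation}
The matrix $M$ differs from $2\operatorname{diag}(|g_l|^2)$ by at most
$C\tau$. By \eqref{g}, $\|M^{-1}\|\leq4$ for small $\tau$. Furthermore,
\[
 |\nabla M|+|J(g_l)|\leq C/r,\qquad|\nabla J(g_l)|\leq C/r^2 .
\]
For small $\tau$, the map $V\mapsto M^{-1}(a-\sum_lV_l^2J(g_l))$ is
therefore a $\frac12$-contraction of a ball $\{|V|\leq C\tau r\}$ into
itself. Its fixed point solves \eqref{algebraic} and is locally Lipschitz in
$x$, with
\[
 |\nabla V|\leq C\big(|\nabla a|+|V|/r+|V|^2/r^2\big)\leq C\tau .
\]
Hence $|\xi|\leq C\tau r$ and $|\nabla\xi|\leq C\tau$.

It follows that $z'=z$ on $H$ and $\Lip z'\leq C$. For small $\tau$,
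\[
 |z'|\leq\tfrac12(1-\tau\tilde\delta)+C\tau^2\tilde\delta\leq\tfrac12,
 \qquad|\partial_1z_1'|\geq\tfrac12-C\tau>0 .
\]
This proves (i). Finally, \eqref{goal} gives
$J(z')+e'\equiv J(z^1)+A\equiv J(z)+e$, which is (ii). We now fix $\tau$,
and then $\eps_0$ and $C_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-compression}}

We approximate $\Psi/|\Psi|$ by Lipschitz maps with growing constants and
apply Lemma~\ref{lem-repair} once for each of them. At each stage the
squared Lipschitz constant grows by a factor $R^2$, while the unrepaired
fraction is $O(R^{-4})$.

Assume $\Psi\neq0$. Put $\rho=|\Psi|^2$, $j=J(\Psi)$ and
$\rho(E)=\int_E\rho$. Let
\[
 \Lambda_k=R^k\,\|\nabla\Psi\|_2/\|\Psi\|_2,\qquad k\geq0,
\]
where $R\geq2C_0$ is an absolute constant to be fixed in Step~3. Until
then, constants do not depend on $R$.

\medskip\noindent\textbf{Step 1. Lipschitz approximations.}
Let $S_k$ be the set of points, outside the null set in \eqref{maximal},
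where $\Psi\neq0$ and $m\leq c\Lambda_k|\Psi|$. These sets increase with
$k$. Summing a geometric series pointwise gives
\begin{equation}\label{S}
 \sum_k\Lambda_k^2\,\rho(S_k^c)\leq C\|m\|_2^2\leq C\|\nabla\Psi\|_2^2 .
\end{equation}
For small $c$, the first estimate in \eqref{maximal} yields
\begin{equation}\label{average}
 \rho(x)\leq4\avg_{B(x,t)}\rho
 \qquad(x\in S_k,\ 0<t\leq1/\Lambda_k).
\end{equation}
The second shows that $\Psi/|\Psi|$ is $\lambda$-Lipschitz on $S_k$, with
$\lambda=Cc\Lambda_k$. Extend it to a $\lambda$-Lipschitz map $f$ into the
unit ball of $\HC$, taking $f=0$ if $S_k$ is empty. The vector
$(f,\min\{1,\lambda\dist(\cdot,S_k)\})\in\HC\oplus\CC$ has norm at least
$\frac12$. Let $u_k$ be its normalization. For small $c$,
\[
 |u_k|=1,\qquad\Lip u_k\leq\Lambda_k,\qquad u_k=\Psi/|\Psi|\text{ on }S_k .
\]
Put $v_k=J(u_k)$. The $H^1$ maps $\sqrt\rho\,u_k$ and $\Psi$ agree on $S_k$,
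so $\rho v_k=j$ almost everywhere there. By continuity, $u_{k+1}=u_k$ on
$\overline{S_k}$.

\medskip\noindent\textbf{Step 2. The iteration.}
We construct increasing closed sets $H_k\subset\overline{S_k}$, maps
$z_k:\RR^3\to\CC^3$ and fields $e_k$ such that
\begin{equation}\label{invariant}
 \begin{gathered}
 |z_k|\leq\tfrac12,\qquad\Lip z_k\leq\Lambda_k,\qquad
 v_k\equiv J(z_k)+e_k,\\
 |e_k|\leq10\Lambda_k\min\{1,\Lambda_k\dist(\cdot,H_k)\}.
 \end{gathered}
\end{equation}
Start with $H_0=\emptyset$, $z_0=0$ and $e_0=v_0$.

Suppose that \eqref{invariant} holds for $k$. Then
$|\curl e_k|\leq C\Lambda_k^2$ by \eqref{curl}. Put
$\Lambda=\Lambda_{k+1}/C_0$. The rescaled data
\[
 H=\Lambda H_k,\qquad z=z_k(\cdot/\Lambda),\qquad
 e=\Lambda^{-1}e_k(\cdot/\Lambda)
\]
satisfy the hypotheses of Lemma~\ref{lem-repair} with $\eps=C/R$, provided
$R$ is large. Apply the lemma and scale back, keeping the names $H',z',e'$.
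Define
\begin{gather*}
 H_{k+1}=H'\cap\overline{S_k},\qquad z_{k+1}=z',\\
 e_{k+1}=e'+\Im\dua{u_{k+1}-u_k}{\nabla(u_{k+1}+u_k)}.
\end{gather*}
We have
$|u_{k+1}-u_k|\leq2\min\{1,\Lambda_{k+1}\dist(\cdot,H_{k+1})\}$. Together
with \eqref{difference} and parts (i) and (ii) of the lemma, this gives
\eqref{invariant} for $k+1$. Moreover, $H_k\subset H_{k+1}$ and
\begin{equation}\label{frozen}
 z_{k+1}=z_k\text{ on }H_k,\qquad
 \nabla z_{k+1}\neq0\text{ almost everywhere off }H_k .
\end{equation}

\medskip\noindent\textbf{Step 3. The mass of the unrepaired sets.}
Let $B_i$ be the Whitney balls of the last application of the lemma, scaled
back. They cover $H_k^c$, their radii are at most $1/\Lambda_k$, and their
doubles lie in $H_k^c$. By \eqref{average}, $\rho\leq4\rho(2B_i)/|B_i|$ on
$S_k\cap B_i$. Part (iii) of the lemma and the bounded overlap give
\[
 \rho(S_k\setminus H')\leq CR^{-4}\sum_i\rho(2B_i)\leq CR^{-4}\rho(H_k^c).
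\]
Thus $\mu_k=\Lambda_k^2\rho(H_k^c)$ satisfies
\[
 \mu_{k+1}\leq R^2\Lambda_k^2\rho(S_k^c)+CR^{-2}\mu_k .
\]
Fix $R$ so large that Step~2 applies and $CR^{-2}\leq\frac12$. Since
$\mu_0=\|\nabla\Psi\|_2^2$, we obtain from \eqref{S}
\begin{equation}\label{sum}
 \sum_k\mu_k\leq C\|\nabla\Psi\|_2^2 .
\end{equation}

\medskip\noindent\textbf{Step 4. Passage to the limit.}
For $i\leq k$ we have $z_k=z_i$ on $H_i$ and $u_k=u_i$ on $S_i$. Hence
$|\nabla z_k|\leq C\Lambda_i$ almost everywhere on $H_i$, and
$|v_k|\leq C\Lambda_i$ almost everywhere on $S_i$. By \eqref{S} and
\eqref{sum},
\begin{equation}\label{energy}
 \int\rho\big(|\nabla z_k|^2+|v_k|^2\big)\leq C\|\nabla\Psi\|_2^2,
 \qquad\int\rho|e_k|^2\leq C\mu_k\longrightarrow0 .
\end{equation}
Write $v_k-e_k=J(z_k)+\nabla\chi_k$ with $\chi_k$ Lipschitz, and set
\[
 \varphi_k=\sqrt\rho\,e^{\ii\chi_k}\big(\sqrt{1-|z_k|^2},\,z_k\big).
\]
Then $|\varphi_k|^2=\rho$ and $J(\varphi_k)=\rho(v_k-e_k)$. Since
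$|z_k|\leq\frac12$ and $|\nabla\sqrt\rho|\leq|\nabla\Psi|$, estimate
\eqref{energy} gives $\|\nabla\varphi_k\|_2\leq C\|\nabla\Psi\|_2$. It also
gives $J(\varphi_k)\to j$ in $L^1$, because $\rho v_k=j$ on $S_k$ and
$\rho(S_k^c)\to0$.

A subsequence of $\varphi_k$ converges to some $\varphi$ weakly in $H^1$,
strongly in $L^2_{\mathrm{loc}}$, and almost everywhere. The limit satisfies
$|\varphi|^2=\rho$, $J(\varphi)=j$ and the energy bound.

Finally, $\bigcup_iH_i$ has full $\rho$-measure by \eqref{sum}. On
$H_{i+1}\setminus H_i$, the vector $\varphi$ is a multiple of
$(\sqrt{1-|z_{i+1}|^2},z_{i+1})$, so the line it spans determines $z_{i+1}$.
The gradient of a Lipschitz map vanishes almost everywhere on each level
set. By \eqref{frozen}, every level set of $z_{i+1}$ therefore meets $H_i^c$
in a null set. Hence $\varphi$ is diffuse. \qed

\subsection{Proof of Proposition~\ref{prop-ortho}}

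Put $\rho=|\varphi|^2$, and $u=\varphi/|\varphi|$ where $\rho>0$. Constant
unitary transformations of $\CC^N$ preserve the density, the current and
diffuseness.

\medskip\noindent\textbf{Step 1. Equal norms.}
We may assume that the Gram matrix of the components is diagonal. For
$\theta\in[0,2\pi]^N$, put
\[
 \varphi^\theta_k=N^{-1/2}\sum_le^{2\pi\ii kl/N}e^{\ii\theta_l}\varphi_l,
 \qquad p_k^\theta=|\varphi_k^\theta|^2/\rho .
\]
This is a unitary transformation, and $\|\varphi_k^\theta\|_2=1$ for all
$k$.

The difference $p_k^\theta(x)-p_k^\theta(y)$ is a trigonometric polynomial
in $\theta$. It vanishes identically only if the products
$u_l\overline{u_n}$, $l\neq n$, agree at $x$ and $y$. These products
determine the line $\CC u$ up to finitely many choices. Indeed, if they all
vanish, the line is a coordinate axis. Otherwise they determine the set of
nonzero components and their relative phases. They also determine the
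moduli, except that two choices may remain when exactly two components are
nonzero.

Since $\varphi$ is diffuse, the polynomial is thus nonzero for almost every
$(x,y)$ with $\rho(x)\rho(y)>0$. By Fubini's theorem there is a $\theta$
such that $p_k^\theta(x)\neq p_k^\theta(y)$ for almost all such $(x,y)$ and
all $k$. Fix it and drop it from the notation. Every level set of $p_k$ in
$\{\rho>0\}$ is then a null set.

\medskip\noindent\textbf{Step 2. Phases that preserve the current.}
For smooth real functions $g_k$ on $[0,1]$, put
\[
 \psi_k=\exp\Big(\ii g_k(p_k)-\ii\sum_lG_l(p_l)\Big)\varphi_k,
 \qquad G_l(p)=\int_0^ptg_l'(t)\,dt .
\]
The map $\varphi\mapsto\psi$ on $\CC^N$ is positively homogeneous of degree
one and smooth off the origin. It is therefore Lipschitz, and $\psi\in H^1$.
Clearly $|\psi_k|=|\varphi_k|$, and
\[
 J(\psi)-J(\varphi)
 =\rho\sum_k\big(p_kg_k'(p_k)-G_k'(p_k)\big)\nabla p_k=0 .
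\]

\medskip\noindent\textbf{Step 3. Orthogonality.}
Take $g_1=0$ and suppose that $g_1,\dots,g_n$ have been chosen. For
$l\leq n$, let $\nu_l$ be the image under $p_{n+1}$ of the complex measure
$e^{-\ii g_l(p_l)}\overline{\varphi_l}\varphi_{n+1}\,dx$. By Step~1 it has
no atoms, and
\[
 \dua{\psi_l}{\psi_{n+1}}_{L^2}=\int_0^1e^{\ii g_{n+1}}\,d\nu_l .
\]
Let $q\neq0$ be a complex polynomial of degree at most $n$. After
cancellation of real zeros, $q(t)/\overline{q(t)}$ is a smooth function of
modulus one on $[0,1]$. Since the $\nu_l$ have no atoms, dominated
convergence shows that
\[
 \Phi(q)=\Big(\int_0^1\frac{q(t)}{\overline{q(t)}}\,d\nu_l(t)\Big)_{l\leq n}
 \in\CC^n
\]
is continuous on the unit sphere of the coefficient space $\CC^{n+1}$. It
satisfies $\Phi(\lambda q)=\lambda^2\Phi(q)$ for $|\lambda|=1$. Thus $\Phi$
is a continuous section of $\mathcal O(2)^{\oplus n}$ over $\CC P^n$. This
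bundle has Euler number $2^n\neq0$, so $\Phi$ has a zero $q$. Choose a
smooth $g_{n+1}$ with $e^{\ii g_{n+1}}=q/\overline q$. By induction, the
$\psi_k$ are orthonormal. \qed

\subsection{Proof of Theorem~\ref{thm-three}}

We first record the plane-wave current shift of \cite[Appendix~C]{CLPT} in
a form that uses one wave for each nonzero component of the shift.

\begin{lemma}[Current shift by plane waves]\label{lem-waves}
Let $n\in\{2,3\}$, $\sqrt\rho\in H^1(\RR^3)$ and $\int\rho=n+1$. Let $v$ be
locally bounded, with $\int\rho|v|^2<\infty$. Suppose that $v\equiv a$,
where $a$ is bounded and Lipschitz and $a_k=0$ for $k>n$. Then
$(\rho,\rho v)\in\Jdet_{n+1}$.
\end{lemma}

\begin{proof}
Write $v=a+\nabla\chi$, so that $\int\rho|\nabla\chi|^2<\infty$. Put
\[
 p_k=\frac1{n+1}+\frac{a_k}K\quad(k\leq n),\qquad
 p_{n+1}=1-\sum_{k\leq n}p_k .
\]
For large $K$ these weights are bounded below by a positive constant. Hence
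\[
 \varphi=\sqrt\rho\,e^{\ii\chi-\ii K(x_1+\dots+x_n)/(n+1)}
 \big(\sqrt{p_1}\,e^{\ii Kx_1},\dots,\sqrt{p_n}\,e^{\ii Kx_n},
      \sqrt{p_{n+1}}\big)
\]
lies in $H^1$, with $|\varphi|^2=\rho$ and $J(\varphi)=\rho(\nabla\chi+a)$.
It is diffuse, since $\varphi_1/\varphi_{n+1}$ has argument $Kx_1$. Apply
Proposition~\ref{prop-ortho}.
\end{proof}

To prove the theorem, use the axial gauge
\[
 a(x)=\int_{-\infty}^{x_3}\big(w_2,-w_1,0\big)(x_1,x_2,t)\,dt .
\]
By \eqref{three-hyp}, $a$ is bounded and Lipschitz, and $w_3\to0$ as
$x_3\to-\infty$. Since $\operatorname{div}w=0$, it follows that $\curl a=w$.
Lemma~\ref{lem-waves} applies with $n=2$. \qed

\subsection{Vortex tube lemma}

We call a real-linear map $F:\RR^3\to\CC^3$ \emph{isotropic} if
$\Im\dua{Fx}{Fy}=0$ for all $x,y$. Let $B$ be the unit ball.

\begin{lemma}[Cost of a thin vortex tube]\label{lem-tube}
For every $\eps>0$ there is $r_0>0$ such that the following holds for
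$0<r\leq r_0$. Let $b$ be a unit vector and let $u\in H^1(B;\CC^3)$ satisfy
$\curl J(u)=fb$. Assume that $f\geq0$, that $f$ vanishes at distance greater
than $r$ from the axis $\RR b$, and that $\int_{B/2}f\geq\eps r^2/2$. Let
$F$ be isotropic, with $|F|\leq r^{-1/10}$. Assume that $Fn=0$ for a unit
vector $n$ with $|n\times b|\geq\frac12$. Then
\[
 \int_B|\nabla u-F|^2\geq c\,\eps r^2\log(1/r).
\]
\end{lemma}

\begin{proof}
\textbf{Step 1. A test field.}
Put $\nu=n\times b/|n\times b|$ and $d=b-(b\cdot n)n$. Both vectors are
orthogonal to $n$, so
\begin{equation}\label{kernel}
 F(\nu\times d)=0,\qquad d\cdot b\geq\tfrac14,\qquad\nu\cdot b=0 .
\end{equation}
Fix $h_0\in C_c^\infty(\RR)$ with integral zero and $h_0=1$ on $[-1,1]$. Put
\[
 h(s)=\sum_{k:\ r\leq2^{-k}\leq r^{3/4}}h_0(2^ks).
\]
For small $r$ we have $h\geq c\log(1/r)$ on $[-r,r]$. The compactly
supported antiderivative $\tilde h$ of $h$ satisfies
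\[
 \|\tilde h\|_2\leq C\sum_{2^{-k}\leq r^{3/4}}2^{-3k/2}\leq Cr^{9/8}.
\]
Fix $0\leq\theta\in C_c^\infty(B)$ with $\theta=1$ on $B/2$, and set
$\psi(x)=\theta(x)h(\nu\cdot x)$.

We claim that $\|\psi\|_{\mathrm{BMO}}\leq C$. The function $h$ differs by
at most $C$ from $\big(\log_2(r^{3/4}/\max\{|s|,r\})\big)_+$, which is a
truncation of a logarithm. Hence $h(\nu\cdot x)$ has BMO norm at most $C$,
and its mean modulus on a ball of radius $t\leq1$ is at most
$C(1+\log(1/t))$. The mean oscillation of $\psi$ on such a ball is therefore
at most $C+Ct(1+\log(1/t))\leq C$. On larger balls it is at most
$C\|\psi\|_1\leq C$.

\medskip\noindent\textbf{Step 2. Testing the equation.}
Write $u=u_0+Fx+\xi$, where $u_0$ is constant and $\xi$ has mean zero on
$B$. Since $F$ is isotropic, \eqref{curl} and \eqref{difference} give
\[
 \int\psi f\,d\cdot b
 =2\int\Im\dua{\xi}{F(\nabla\psi\times d)}+\int\psi\,d\cdot\curl J(\xi).
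\]
By \eqref{kernel}, the left-hand side is at least $c\eps r^2\log(1/r)$. The
last term is at most $C\|\nabla\xi\|_2^2$, by \eqref{bmo}. Again by
\eqref{kernel},
$F(\nabla\psi\times d)=h(\nu\cdot x)F(\nabla\theta\times d)$. An integration
by parts in the direction $\nu$ and Poincar\'e's inequality bound the middle
term by $C|F|\,r^{9/8}\|\nabla\xi\|_2$. Thus
\[
 c\eps r^2\log(1/r)
 \leq Cr^{41/40}\|\nabla\xi\|_2+C\|\nabla\xi\|_2^2
 \leq Cr^{41/20}+C\|\nabla\xi\|_2^2 .
\]
For small $r$ the term $Cr^{41/20}$ is absorbed on the left.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm-counter} and~\ref{thm-main}}

For an open cube $Q$ and a field $v$ on $Q$, put
\[
 \EC_Q(v)=\inf\Big\{\int_Q|\nabla u|^2:\
 u\in H^1(Q;\CC^3),\ |u|=1,\ J(u)=v\Big\}.
\]

\begin{lemma}[Small velocities of large energy]\label{lem-large}
For every cube $Q$ there are fields $v\in C_c^\infty(Q;\RR^3)$ of
arbitrarily small $C^1$ norm with $\EC_Q(v)>1$.
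\end{lemma}

\begin{proof}
\textbf{Step 1. A vortex ring with two straight sides.}
Let $Q_0=(-5,5)^3$. Fix $\sigma\in C^\infty(\RR^2)$ with regular value $0$
and with $\sigma\geq1$ outside a compact subset of $(-5,5)^2$. We require
that $\sigma=x_1-3$ on the unit disc around $(3,0)$ and that $\sigma=x_2-3$
on the unit disc around $(0,3)$.

Fix a smooth $\Theta:\RR^2\setminus\{0\}\to\RR/\ZZ$ that equals the polar
angle divided by $2\pi$ near the origin and vanishes outside the half-strip
$\{y_1<1,\ |y_2|<1\}$. Fix a smooth nondecreasing $\kappa$ with $\kappa=0$
on $[0,\frac12]$ and $\kappa=1$ on $[1,\infty)$. For small $r$, consider the
smooth one-form $r^2\kappa(|y|/r)\,d\Theta(y)$. Its exterior derivative is
nonnegative, is supported in $\{|y|\leq r\}$, and has integral $r^2$. On
bounded sets, the form and its first derivatives are bounded by
$Cr^2/\max\{|y|,r\}^2$.

Let $a_r\in C_c^\infty(Q_0;\RR^3)$ be its pullback under
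$x\mapsto(\sigma(x_1,x_2),x_3)$. This map is a submersion along the preimage
of the origin. Hence, with an absolute constant $C_1$,
\begin{equation}\label{ring}
 |a_r|+|\nabla a_r|\leq C_1,\qquad
 \avg_{Q_0}|\nabla a_r|^2\leq C_1r^2,\qquad
 |\supp\curl a_r|\leq C_1r^2|Q_0|.
\end{equation}
In the unit balls around $(3,0,0)$ and $(0,3,0)$, the field $\curl a_r$ is a
straight tube of radius $r$ and flux $r^2$. The two directions $b$ are
orthogonal, so every unit vector $n$ satisfies $|n\times b|\geq\frac12$ for
one of them. Lemma~\ref{lem-tube} therefore gives, for $r\leq r_0(\eps)$,
\begin{equation}\label{ring-cost}
 \curl J(u)=\eps\curl a_r\text{ on }Q_0\quad\Longrightarrow\quad
 \avg_{Q_0}|\nabla u-F|^2\geq\omega:=c\eps r^2\log(1/r)
\end{equation}
for every noninjective isotropic $F$ with $|F|\leq r^{-1/10}$.

\medskip\noindent\textbf{Step 2. Successive generations.}
Suppose that, for some $\eps>0$, we have $\EC_Q(v)\leq1$ for all
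$v\in C_c^\infty(Q;\RR^3)$ with $|v|\leq\eps$ and
$|\nabla v|\leq(1+C_1)\eps$. Take $r$ small and put
$K=\lfloor1/(12C_1r^2)\rfloor$. We construct $v_0=0,v_1,\dots,v_K$ in
$C_c^\infty(Q;\RR^3)$ with
\begin{equation}\label{generations}
 \begin{gathered}
 |v_k|\leq k\eps/K,\qquad|\nabla v_k|\leq(1+C_1)\eps,\\
 |\supp\curl v_k|\leq kC_1r^2|Q|,\qquad
 \|\nabla v_k\|_2^2\leq2kC_1r^2\eps^2|Q|,
 \end{gathered}
\end{equation}
and with
\begin{equation}\label{gain}
 \EC_Q(v_{k+1})\geq\EC_Q(v_k)+\omega|Q|/4 .
\end{equation}
Then $\EC_Q(v_K)\geq c\eps|Q|\log(1/r)$, which is a contradiction for small
$r$.

Given $v=v_k$ with $k<K$, consider the open set
\[
 Z=\{x\in Q\setminus\supp\curl v:\ |\nabla v(x)|<\eps\}.
\]
By \eqref{generations} and Chebyshev's inequality, $|Z|\geq\frac34|Q|$. For
$\ell>0$, put
\[
 v^\ell(x)=v(x)+\eps\ell\sum_ya_r\big((x-y)/\ell\big),
\]
where $y$ runs over the points of $10\ell\ZZ^3$ with $y+\ell Q_0\subset Z$.
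As $\ell\to0$, these cubes exhaust $Z$ in measure, $v^\ell\to v$ uniformly,
and $\nabla v^\ell\rightharpoonup\nabla v$ in $L^2$. By \eqref{ring},
$v^\ell$ satisfies \eqref{generations} with $k+1$ for all small $\ell$. It
remains to verify \eqref{gain} for one such $\ell$.

\medskip\noindent\textbf{Step 3. The energy gain.}
Choose competitors $u^\ell$ for $\EC_Q(v^\ell)$ whose energy is within
$\ell$ of the infimum. Along a sequence $\ell\to0$, they converge weakly in
$H^1$ and strongly in $L^2$ to some $u$. The limit satisfies $|u|=1$,
$J(u)=v$ and $\|\nabla u\|_2\leq1$. Define the covariant derivative
\[
 F(x)=\nabla u(x)-\ii\,u(x)\otimes v(x).
\]
Since $\dua u{\partial_lu}=\ii v_l$, this is the projection of $\nabla u(x)$
onto the complex orthogonal complement of $u(x)$, which is a copy of
$\CC^2$. By \eqref{curl}, $F(x)$ is isotropic for almost every $x\in Z$. A
real subspace of $\CC^2$ on which $\Im\dua\cdot\cdot$ vanishes has dimension
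at most two. Hence $F(x)$ is not injective. Since $|F|\leq|\nabla u|$, the
set $Z'=\{x\in Z:|F(x)|\leq r^{-1/10}\}$ has measure at least $|Q|/2$ when
$r^{1/5}\leq|Q|/4$.

Let $x\in Z'$ lie in one of the chosen cubes, denoted $Q_\ell(x)$. The map
\[
 U_x(x')=e^{-\ii v(x)\cdot(x'-x)}u^\ell(x')
\]
satisfies $\curl J(U_x)=\curl v^\ell$. Rescale $Q_\ell(x)$ to $Q_0$ and
divide $U_x$ by $\ell$. Then \eqref{ring-cost} gives, for almost every such
$x$,
\[
 \avg_{x'\in Q_\ell(x)}|\nabla U_x(x')-F(x)|^2\geq\omega .
\]
The expression inside the modulus equals $\nabla u^\ell(x')-\nabla u(x')$
plus
\[
 \big(\nabla u(x')-\nabla u(x)\big)
 -\ii\big(u^\ell(x')-u(x)\big)\otimes v(x)
 +O\big(\ell(1+|\nabla u^\ell(x')|)\big).
\]
The square of this remainder, averaged over $x'$ and integrated over $x$,
tends to zero. This follows from the continuity of translations in $L^2$ and
the strong convergence of $u^\ell$. Therefore
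$\liminf\|\nabla u^\ell-\nabla u\|_2^2\geq\omega|Q|/2$. By weak convergence,
\[
 \liminf\EC_Q(v^\ell)
 =\|\nabla u\|_2^2+\liminf\|\nabla u^\ell-\nabla u\|_2^2
 \geq\EC_Q(v)+\omega|Q|/2 .
\]
Thus $v_{k+1}=v^\ell$ satisfies \eqref{gain} for a suitable small $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-counter}]
Choose disjoint cubes $Q_i\subset(0,1)^3$, $i\geq1$. By
Lemma~\ref{lem-large} there are $v^{(i)}\in C_c^\infty(Q_i;\RR^3)$ with
$\|v^{(i)}\|_{C^1}\leq2^{-i}$ and $\EC_{Q_i}(v^{(i)})>1$. Put
$v=\sum_iv^{(i)}\in C_c^1$.

Suppose that $\varphi\in H^1(\RR^3;\CC^N)$ has the pair $(\rho,\rho v)$, and
regard $\CC^N$ as a subspace of $\CC^3$. On the unit cube,
$u=\varphi/\sqrt\rho$ is an $H^1$ map with $|u|=1$ and $J(u)=v$. Its energy
exceeds one on each $Q_i$, which is impossible. Hence
$(\rho,\rho v)\notin\Jdet_N$.

On the other hand, Lemma~\ref{lem-waves} with $n=3$ and $a=v$ gives
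orthonormal $\psi_1,\dots,\psi_4\in H^1$ with the pair
$\frac4N(\rho,\rho v)$. The density matrix
$\frac N4\sum_k|\psi_k\rangle\langle\psi_k|$ shows that
$(\rho,\rho v)\in\Jmix_N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Always $\Jdet_N\subset\Jmix_N$, and the inclusion is strict for $N\leq3$ by
Theorem~\ref{thm-counter}. For $N\geq4$, apply Theorem~\ref{thm-compression}
to the map \eqref{purification}. Append $N-4$ zero components, which
preserves diffuseness, and apply Proposition~\ref{prop-ortho}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-jacobian}}

Identify the target $\RR^2$ with $\CC\subset\CC^3$, and regard a planar map
$u$ as independent of $x_3$. Then $\curl J(u)=(0,0,2\det\nabla u)$. In
particular, the Jacobian is continuous from weak $H^1$ to distributions. For
an open square $Q$, let $\EC'_Q(f)$ be the infimum of $\int_Q|\nabla u|^2$
over all $u\in H^1(Q;\CC)$ with $\det\nabla u=f$.

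\medskip\noindent\textbf{Step 1. Successive generations.}
Fix $\eps>0$. Suppose that $\EC'_Q(f)\leq1$ for all $f\in C_c^\infty(Q)$
with $\int f=0$ and $|f|\leq\eps$. Fix a smooth $0\leq g\leq1$, supported in
the unit disc, with $\int g=1$. With $p=(3,0)$ and $r$ small, put
\[
 g_r(x)=g\big((x-p)/r\big)-g\big((x+p)/r\big).
\]
Let $f$ be as above with $|\supp f|\leq|Q|/4$, and put
$Z=Q\setminus\supp f$. Define
\[
 f^\ell(x)=f(x)+\eps\sum_yg_r\big((x-y)/\ell\big),
\]
where $y\in10\ell\ZZ^2$ and $y+(-5\ell,5\ell)^2\subset Z$. Then
$|f^\ell|\leq\eps$, $\int f^\ell=0$, and
$|\supp f^\ell|\leq|\supp f|+r^2|Q|$. Moreover, $f^\ell\to f$ in
distributions as $\ell\to0$.

\medskip\noindent\textbf{Step 2. The energy gain.}
Along a sequence $\ell\to0$, almost minimizers $u^\ell$ of mean zero
converge weakly in $H^1$ to a solution of $\det\nabla u=f$. At almost every
$x\in Z$, the matrix $F=\nabla u(x)$ is singular. As a map on $\RR^3$ it is
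therefore isotropic, and it has a kernel vector orthogonal to $b=(0,0,1)$.
For small $r$, the bound $|F|\leq r^{-1/10}$ holds on a subset of $Z$ of
measure at least $|Q|/2$. If such an $x$ lies in a chosen square
$Q_\ell(x)$, Lemma~\ref{lem-tube}, applied around the positive bump, gives
\[
 \avg_{Q_\ell(x)}|\nabla u^\ell-\nabla u(x)|^2\geq c\eps r^2\log(1/r).
\]
Integrating over $x$ and using the continuity of translations, we get
$\liminf\|\nabla u^\ell-\nabla u\|_2^2\geq c\eps r^2\log(1/r)|Q|$. By weak
convergence, for a suitable small $\ell$,
\[
 \EC'_Q(f^\ell)\geq\EC'_Q(f)+c\eps r^2\log(1/r)|Q| .
\]
Starting from $f=0$, this step can be repeated $\lfloor1/(4r^2)\rfloor$
times. The final energy is at least $c\eps|Q|\log(1/r)$, which exceeds one
for small $r$. This contradicts the assumption of Step~1.

\medskip\noindent\textbf{Step 3. Assembly.}
Choose disjoint squares $Q_i\subset(0,1)^2$, $i\geq1$. By Steps~1 and~2
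there are $f_i\in C_c^\infty(Q_i)$ with $\int f_i=0$, $|f_i|\leq2^{-i}$ and
$\EC'_{Q_i}(f_i)>1$. The sum $f=\sum_if_i$ is continuous, compactly
supported and of mean zero. Any solution of $\det\nabla u=f$ would have
infinite energy on the unit square. \qed

\end{document}
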